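\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\renewcommand{\P}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\on}[1]{\operatorname{#1}}

\title[The integral Tate conjecture for $2$-cycles]{On the integral Tate conjecture for $2$-cycles on rationally connected fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a smooth projective variety of any dimension over $\overline{\F}_p$, with $p$ odd. Suppose that $X$ is separably rationally connected, or is fibred in such varieties over a curve or, subject to a separability condition, over a surface. We show that the Tate conjecture for fourfolds implies the integral Tate conjecture for $2$-cycles on $X$ at every odd prime $\ell\neq p$. We deduce a Graber--Harris--Starr theorem for zero-cycles over function fields of surfaces. The complex analogues of both statements are false.
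\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $p$ be an odd prime, $k$ an algebraic closure of $\F_p$, $\ell\neq p$ a prime, and $X$ a smooth projective connected $k$-variety of dimension $d$. Set $H_{2i}(X):=H^{2d-2i}(X,\Z_\ell(d-i))$. The absolute Galois group of a finite field of definition of $X$ acts on this module. The elements with finite orbit are called Tate classes and form a submodule $H_{2i}(X)^{(1)}$. According to the Tate conjecture, the cycle map
\begin{equation}\label{cyc}
CH_i(X)\otimes_\Z\Z_\ell\longrightarrow H_{2i}(X)^{(1)}
\end{equation}
has finite cokernel. The map need not be surjective; see \cite[\S2]{CTSz} and \cite{Ben}. For $i=0$, $1$ and $d-1$, however, surjectivity is known or follows from the Tate conjecture. We prove a result of the same kind for $i=2$, for rationally connected fibrations over a base of dimension at most $2$.

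\subsection{Previous results}
The case of $1$-cycles is governed by the following theorem.

\begin{thm}[Schoen {\cite[Theorem 0.5]{Sch}}]\label{schoen}
If the Tate conjecture holds for divisors on all smooth projective surfaces over $k$, then \eqref{cyc} is surjective for $i=1$ and all $X$.
\end{thm}

Much of the later work concerns stronger forms of this statement, over a finite field of definition. They are related to unramified cohomology \cite{CTK} and to the local-global principle for zero-cycles over function fields of curves. Parimala and Suresh \cite{PaS} treated conic bundles over surfaces, and Scavia \cite{Sca} certain products of a curve and a surface. Scavia and Suzuki \cite{SS} treated the cube of the Fermat cubic and, under the Tate conjecture and for almost all $\ell$, liftable varieties. Building on \cite{KT} and \cite{Tia}, Tian and Xu \cite{TX} settled unconditionally the case of separably rationally connected fibrations over a curve. Over $\C$, Hu and Wu \cite{HW} proved the integral Hodge conjecture for $1$-cycles on rationally connected fibrations over a base of dimension at most $2$.

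For $2$-cycles, the positive results known to us concern particular families, such as cubic fourfolds \cite{CP}. Rational connectedness is not sufficient over $\C$: Schreieder \cite{Schr} constructed unirational fourfolds for which the integral Hodge conjecture for $2$-cycles fails.

Two-cycles are the cycles that matter for the arithmetic of function fields of surfaces. Over the function field of a curve over an algebraically closed field, every smooth projective separably rationally connected variety has a point, by Graber, Harris and Starr \cite{GHS} and de Jong and Starr \cite{dJS}. Over the function field of a complex surface there may not even be a zero-cycle of degree $1$, although no cohomological obstruction is present (Remark \ref{sharp}). The existence theorem of de Jong, He and Starr \cite{dJHS} requires the much stronger hypothesis of rational simple connectedness. This leads to the following question.

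\begin{question}\label{q}
Let $X\to B$ be a separably rationally connected fibration over a surface over $k$. If some Tate class in $H_4(X)$ has degree $1$ over $B$, does the generic fibre have a zero-cycle of degree prime to $\ell$?
\end{question}

\subsection{Main results}
Let $f\colon X\to B$ be a morphism of smooth projective connected varieties. We write $B^\circ$ for the open subset of $B$ over which $f$ is smooth with separably rationally connected fibres.

\begin{defn}\label{adm}
We call $f$ an \emph{admissible fibration} if $\dim B\leq 2$, if $B^\circ$ is non-empty, and if the following holds when $\dim B=2$: over some smooth ample curve $H\subset B$ meeting $B^\circ$, the morphism $f$ has a section contained in its smooth locus.
\end{defn}

The last condition is a separability condition. By \cite{dJS}, it holds as soon as $f^{-1}(H)$ is smooth. By Bertini's theorem it is therefore automatic in characteristic zero, and it holds for the reduction of a fibration defined over a number field at all but finitely many primes.

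We use the following instance of the Tate conjecture with rational coefficients.
\begin{itemize}
\item[$(T_\ell)$] For every smooth projective fourfold $Y$ over $k$, the map $CH^2(Y)\otimes\Q_\ell\to H^4(Y,\Q_\ell(2))^{(1)}$ is surjective.
\end{itemize}
Taking products with $\P^2$, one sees that $(T_\ell)$ implies the hypothesis of Theorem \ref{schoen}.

\begin{thm}\label{main}
Assume $(T_\ell)$, and let $f\colon X\to B$ be an admissible fibration over $k$. Then the cokernel of
\[CH_2(X)\otimes_\Z\Z_\ell\longrightarrow H_4(X)^{(1)}\]
is killed by $4$. In particular, this map is surjective if $\ell$ is odd.
\end{thm}

There is no restriction on the dimension of $X$. When $B$ is a point, the theorem applies to every smooth projective separably rationally connected variety. When $B$ is a surface, it answers Question \ref{q} for admissible fibrations and odd $\ell$, under $(T_\ell)$. Recall that the index of a variety is the positive generator of the group of degrees of its zero-cycles.

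\begin{cor}\label{index}
Let $f\colon X\to B$ be an admissible fibration over a surface, with generic fibre $V$.
\begin{enumerate}[label=\emph{(\alph*)}]
\item If $\ell$ is odd and $(T_\ell)$ holds, then the index of $V$ generates the ideal $f_*H_4(X)^{(1)}$ of $H_4(B)=\Z_\ell$.
\item Suppose that $X$ is an ample divisor in $B\times\P^n$, with $n\geq4$, that $f$ is the projection, and that the degree $a$ of $V\subset\P^n_{k(B)}$ is prime to $2p$. If $(T_\ell)$ holds for all $\ell\mid a$, then $V$ has a zero-cycle of degree $1$.
\end{enumerate}
\end{cor}

Over $\C$, part (b) already fails for cubic threefolds over $\P^2$. We also obtain a vanishing theorem for families of rational surfaces over an arbitrary surface.

\begin{cor}\label{h3}
Assume $(T_\ell)$, with $\ell$ odd. If $X$ is a fourfold with an admissible fibration over a surface, then $H^3_{\on{nr}}(k(X),\Q_\ell/\Z_\ell(2))=0$.
\end{cor}

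These results are conditional, and some form of the Tate conjecture is unavoidable (Remark \ref{nec}). We do not know whether the factor $4$ is needed. We prove nothing about $2$-cycles on arbitrary varieties, or about cycles defined over a given finite field.

\subsection{Ideas of the proof}
A curve in a parameter space of curves on $X$ sweeps out a $2$-cycle. We show that if $w\in H_4(X)^{(1)}$, then $4w$ is swept out, up to algebraic classes, by a Tate class on a \emph{smooth} parameter space. Theorem \ref{schoen} then applies. There are three steps.
\begin{itemize}
\item Schoen's monodromy argument lifts $w$ to a Tate class $w'$ on a smooth fourfold $Y\subset X$ (Lemma \ref{lift}). By $(T_\ell)$, a multiple $Nw'$ is the class of a cycle $\Gamma$. The fourfold $Y$ is usually of general type.
\item Let $\zeta$ be a primitive $N$-th root of unity. The norm residue theorem shows that $\zeta\cdot\Gamma$ vanishes in $CH^3(Y,1)$. We turn this relation into a vector bundle on $Y\times\Sigma$, where $\Sigma$ is an explicit singular affine surface. Its degeneracy loci form a family of curves that sweeps out $4w'$ (Theorem \ref{family}). The base of this family is singular. The use of the norm residue theorem to study divisibility of cycle classes comes from Colliot-Th\'el\`ene and Voisin \cite{CTV} and from \cite{CTK}.
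\item We attach teeth to all the curves of the family at once, so that they become smooth points of a parameter space (Theorem \ref{smooth}). Combs go back to Koll\'ar, Miyaoka and Mori \cite{KMM}, and Koll\'ar and Tian \cite{KT} smoothed families over one-dimensional bases. To handle bases of any dimension, we make all the curves pass through a few fixed points, where we attach non-reduced teeth of large multiplicity. One tooth lies over a multiple of the ample curve $H$. The remaining obstructions then come from the Picard scheme of $B$, as in the theory of semiregularity \cite{Blo}, and we remove them by fixing a linear system on $B$.
\end{itemize}
Theorems \ref{smooth} and \ref{family} are unconditional.

\subsection*{Notation}
Schemes are separated and of finite type over $k$, apart from Hilbert schemes. Cohomology is \'etale unless stated otherwise. Galois actions and weights refer to a finite subfield of $k$ over which the objects under consideration are defined. We abbreviate ``local complete intersection'' to lci. For a morphism $f\colon X\to B$ of smooth varieties, $T_{X/B}$ is the kernel of $df$. A morphism $r\colon\P^1\to V$ is very free if $r^*T_V$ is ample.

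\section{Preliminaries}

\subsection{Homology}
For a scheme $S$, put
\[H_{2i}(S):=\on{Hom}\bigl(H^{2i}(S,\Q_\ell/\Z_\ell(i)),\Q_\ell/\Z_\ell\bigr).\]
This is a finitely generated $\Z_\ell$-module, covariant in $S$. Its quotient by its torsion submodule is $\on{Hom}(H^{2i}(S,\Z_\ell(i)),\Z_\ell)$. For $S$ smooth and projective, Poincar\'e duality identifies it with the module of the introduction. Tate classes are defined as before. A class that is a Tate class modulo torsion is a Tate class.

\begin{lemma}\label{acyclic}
Let $\pi\colon S\to S_0$ be smooth of relative dimension $n$. Suppose that each closed fibre is the complement in $\A^n$ of a closed subset of codimension at least $2$. Then $\pi$ induces isomorphisms on $H^2(-,\Z_\ell(1))$ and on $H_2$.
\end{lemma}

\begin{proof}
Let $\Lambda=\Z/\ell^a$ and $K=R\pi_!\Lambda(n)[2n]$. By proper base change, the cone of the trace map $K\to\Lambda$ lies in degrees $\leq-4$. By duality, $H^2(S,\Lambda)=\on{Hom}(K,\Lambda[2])=H^2(S_0,\Lambda)$. Now pass to the limit in $a$.
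\end{proof}

\subsection{Cylinder map}
Let $V$ be smooth and projective. A \emph{family of curves} in $V$ over $S$ is a closed subscheme $\mc Z\subset V\times S$, flat over $S$, with fibres of dimension $1$. Let $\pi\colon\mc Z\to S$ be the projection and $\Lambda=\Z/\ell^a$. Pull-back to $\mc Z$, followed by the trace map $R\pi_*\Lambda(1)[2]\to R^2\pi_*\Lambda(1)\to\Lambda$ of \cite[XVIII, 2.9]{SGA4}, gives
\[\mc Z^*\colon H^4(V,\Lambda(2))\to H^2(S,\Lambda(1)),\qquad\text{and dually}\qquad\mc Z_*\colon H_2(S)\to H_4(V).\]
These maps commute with base change in $S$. For $S$ smooth they are given by the correspondence $[\mc Z]$.

On each stalk of $R^2\pi_*\Lambda(1)$, the trace is the sum of the traces of the reduced components, weighted by their multiplicities. This has two consequences.
\begin{enumerate}[label=(C\arabic*)]
\item If $\mc Z$ is a union of families of curves $\mc Z_i$ whose pairwise intersections are finite over $S$, then $\mc Z_*=\sum\mc Z_{i*}$.
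\item If $\mc Z$ is a nilpotent thickening, of constant multiplicity, of $R\times S$ for an integral curve $R\subset V$, then $\mc Z_*=0$. Indeed, $(R\times S)^*$ factors through $H^2(\on{Spec}k,\Lambda(1))=0$.
\end{enumerate}

\begin{lemma}\label{open}
Assume $(T_\ell)$. Let $U$ be a smooth subscheme of finite type of $\on{Hilb}(V)$ parametrizing curves, with universal family $\mc Z$. Then $\mc Z_*$ sends $H_2(U)^{(1)}$ into the image of $CH_2(V)\otimes\Z_\ell$.
\end{lemma}

\begin{proof}
We may assume that $U$ is connected. Let $\overline U$ be its closure in the Hilbert scheme. By Gabber's theorem \cite[Theorem 2.1]{IT}, there are a smooth projective connected $P$ and a generically finite surjection $a\colon P\to\overline U$ of degree prime to $\ell$. Let $P^\circ=a^{-1}(U)$. The morphism $P^\circ\to U$ is proper, between smooth varieties of the same dimension. It therefore has a Gysin map on cohomology, with $a_*a^*=\deg a$. Dually, $H_2(P^\circ)\to H_2(U)$ has a Galois-equivariant section.

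A Tate class $u$ on $U$ thus lifts to a Tate class on $P^\circ$. Its image $u'\in H_2(P)$ satisfies $\mc Z_{P*}u'=\mc Z_*u$, where $\mc Z_P$ is the family induced on $P$. By Theorem \ref{schoen}, $u'$ is algebraic, and hence so is $\mc Z_{P*}u'$.
\end{proof}

\subsection{Sections}
A smooth projective separably rationally connected variety has a very free curve through any two points \cite[IV.3.9]{Kol}. We also need the following standard result; see \cite[2.13]{KMM}, \cite[II.7.10, IV.6.10]{Kol} and \cite[\S2]{GHS}.

\begin{lemma}\label{sections}
Let $f\colon X\to B$ be an admissible fibration over a surface, with $H$ as in Definition \ref{adm}. Let $x\in X(k)$ lie over $H\cap B^\circ$, and let $\Delta$ be a divisor on $H$. Then $f$ has a section $s$ over $H$ which passes through $x$, lies in the smooth locus of $f$, and satisfies $H^1(H,s^*T_{X/B}(-\Delta))=0$.
\end{lemma}

To obtain $s$, one starts from the given section. One attaches a very free curve joining it to $x$ inside a fibre, and many very free curves with general tangent directions in other fibres. One then smooths the comb, keeping $x$ fixed.

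\subsection{Lifting Tate classes}
The next lemma is Schoen's monodromy argument \cite{Sch}, \cite{CTSz}, applied in dimension $4$ instead of $2$. It is the only place where we use that $p$ is odd.

\begin{lemma}\label{lift}
Let $(Y_t)$ be a Lefschetz pencil on a smooth projective connected fivefold $W$, and let $U\subset\P^1$ be a non-empty open set of smooth members. Every $w\in H_4(W)^{(1)}$ is the image of an element of $H_4(Y_t)^{(1)}$, for some $t\in U(k)$.
\end{lemma}

\begin{proof}
Choose a finite field of definition $\F$ whose Galois group fixes $w$. The group $\pi_1(U_\F)$ acts on $M=H^4(Y_{\bar\eta},\Z_\ell(2))$, where $\bar\eta$ is a geometric generic point. The Gysin map $j\colon M\to H_4(W)$ is equivariant, and is surjective by the weak Lefschetz theorem. By the hard Lefschetz theorem, $M\otimes\Q_\ell=I\oplus V$, where $V=\ker(j)\otimes\Q_\ell$ is the vanishing cohomology and $I$ maps isomorphically onto $H_4(W)\otimes\Q_\ell$. The intersection form on $V$ is non-degenerate.

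The $V$-components of the elements of $j^{-1}(w)$ form a translate $\Omega\subset V$ of a lattice. Their common $I$-component is invariant. It is therefore enough to find a closed point of $U_\F$ such that a power of its Frobenius fixes an element of $\Omega$. We may assume that $V\neq0$.

Let $G_0\subset G\subset\on O(V)$ be the geometric and arithmetic monodromy groups. The group $G_0$ contains the reflection $s_\delta$ in a vanishing cycle $\delta$, and it acts absolutely irreducibly \cite[\S5]{WeilI}. It is either finite or open in $\on O(V)$ \cite[4.4.1]{WeilII}. If $G_0$ is finite, then so is $G$, because $G$ normalizes $G_0$ and the centralizer of $G_0$ in $\on O(V)$ is $\{\pm1\}$. In that case any closed point works.

Suppose that $G_0$ is open. Put $V_1=\langle v\rangle$ if $\dim V$ is odd and $V_1=\langle v,\delta\rangle$ if $\dim V$ is even. Here $v\in\Omega$ is chosen so that $V_1$ is non-degenerate of dimension $1$, respectively $2$. As $V_1^\perp$ has even dimension, there is $g_1\in G_0\cap\on{SO}(V_1^\perp)$ with no eigenvalue $\pm1$ on $V_1^\perp$. Put $g_0=g_1$ in the odd case and $g_0=s_\delta g_1$ in the even case.

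An isometry of determinant $1$ in odd dimension has the eigenvalue $1$. An isometry of determinant $-1$ in even dimension has both eigenvalues $1$ and $-1$. Hence, for $g\in G$ close to $g_0$, the space $\ker(g^2-1)$ has the same dimension as $V_1=\ker(g_0^2-1)$ and is close to it. It therefore meets the open set $\Omega$. By the Chebotarev density theorem, some such $g$ is a Frobenius element.
\end{proof}

\section{Smoothing families of curves}

The constructions of this section work over any algebraically closed field. Let $f\colon X\to B$ be an admissible fibration over a surface, with $\dim X\geq3$, and fix $H$ as in Definition \ref{adm}. Put $X'=X\times\P^1$, identify $X$ with $X\times\{0\}$, and let $f'\colon X'\to B$ be the projection. Its relative dimension is $e:=\dim X-1$.

A \emph{marking} consists of points $x_0,\dots,x_e\in X(k)$ and tangent vectors $\xi_i\in T_{x_i}X$ such that:
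\begin{itemize}
\item the points $b_i=f(x_i)$ are distinct and lie in $B^\circ$, and $b_i\in H$ if and only if $i=0$;
\item $df(\xi_i)\neq0$ for all $i$, and $df(\xi_0)$ is not tangent to $H$.
\end{itemize}
A curve is \emph{marked} if it is integral and lci, and each $x_i$ is a smooth point of it with tangent direction $\xi_i$.

\begin{thm}\label{smooth}
Let $S$ be a reduced affine scheme and $\mc C\subset X\times S$ a family of curves. Suppose that its closed fibres $C_s$ are marked and that the divisors $f_*[C_s]$ are linearly equivalent. Then there are a smooth subscheme $U\subset\on{Hilb}(X')$ of finite type parametrizing curves, with universal family $\mc Z_U$, and a morphism $\varphi\colon S\to U$ such that
\[\mc Z_{U*}\circ\varphi_*=\mc C_*\colon H_2(S)\longrightarrow H_4(X').\]
\end{thm}

\subsection{Construction of the combs}
For $1\leq i\leq e$, choose a very free curve $r_i\colon\P^1\to X_{b_i}$ with $r_i(0)=x_i$. Then $\rho_i=(r_i,\on{id})$ is a very free closed immersion into $X'_{b_i}$, whose image meets $X$ only at $x_i$. Choose an ample line bundle $A$ on $X'$, trivialized near each $x_i$, such that $T_{X'}\otimes A$ is globally generated and such that there are sections
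\[v_1,\dots,v_e\in H^0(X',T_{X'/B}\otimes A)\]
which form a basis at $x_0$ and satisfy $v_i(x_i)=\rho_i'(0)$. Fix an integer $m\geq2$ with
\begin{equation}\label{m}
m>\deg(\omega_{C_s}\otimes A|_{C_s})\quad\text{for all $s\in S(k)$},\qquad H^1(B,\OO_B(mH))=0.
\end{equation}

For $0\leq i\leq e$, the section $\{x_i\}\times S$ lies in the smooth locus of $\mc C\to S$. Let $\mc D_i\subset\mc C$ be $m$ times this Cartier divisor. Choose a local function $z_i$ on $B$ vanishing at $b_i$, with $dz_i(df(\xi_i))\neq0$; for $z_0$ take an equation of $H$. Then $\OO_{\mc D_i}=\OO_S[z_i]/(z_i^m)$. In particular, $\mc D_i\to B\times S$ is a closed immersion.

\emph{Vertical teeth.} Let $i\geq1$ and $\Delta_i=\on{Spec}(\OO_{X',x_i}/\mathfrak m^m)$. The vector field $v_i$ defines a $B$-morphism $\on{Spec}k[\epsilon]\times\Delta_i\to X'$, where $\epsilon^2=0$. We view $\on{Spec}k[\epsilon]$ as the double point at $0\in\P^1$. This morphism and $\rho_i$ have a common extension to a $B$-morphism $\P^1\times\Delta_i\to X'$, because the successive obstructions lie in
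\[H^1(\P^1,\rho_i^*T_{X'/B}(-2))=0.\]
Since $\mc D_i\to X'$ factors through $\Delta_i$, we obtain a morphism $\P^1\times\mc D_i\to X'\times S$ over $B\times S$. It is a closed immersion, because $\rho_i$ and $\mc D_i\to B\times S$ are. Let $\mc R_i$ be its image.

\emph{The horizontal tooth.} There is a section $\sigma\colon H\to X'$ contained in the smooth locus of $f'$, meeting $X$ exactly at $x_0$, and such that
\begin{equation}\label{free}
H^1\bigl(H,\sigma^*T_{X'/B}(-b_0-jH)\bigr)=0\qquad(0\leq j<m).
\end{equation}
Its first component is supplied by Lemma \ref{sections}. For the second, take a rational function on $H$ of large degree whose only zero is $b_0$.

View $\mc D_0$ as a Cartier divisor on $mH\times S$. It meets $H\times S$ in $\{b_0\}\times S$. Hence $\sigma$ and the inclusion $\mc D_0\subset X'\times S$ glue to a section of $X'\times S\to B\times S$ over $(H\times S)\cup\mc D_0$. For $1\leq j<m$, the ideal of $(jH\times S)\cup\mc D_0$ in $((j+1)H\times S)\cup\mc D_0$ has square zero and is isomorphic to $\OO_H(-b_0-jH)\boxtimes\OO_S$. As $S$ is affine, \eqref{free} shows that the section extends to $mH\times S$. Let $\mc R_0$ be its image.

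The schemes $\mc R_0,\dots,\mc R_e$ are pairwise disjoint. The intersection $\mc C\cap\mc R_i$ is supported on $\{x_i\}\times S$ and contains $\mc D_i$. Since $z_i^m$ vanishes on $\mc R_i$, it equals $\mc D_i$. Put $\mc Z=\mc C\cup\mc R_0\cup\dots\cup\mc R_e$. The exact sequence
\[0\to\OO_{\mc Z}\to\OO_{\mc C}\oplus\bigoplus_i\OO_{\mc R_i}\to\bigoplus_i\OO_{\mc D_i}\to0\]
shows that $\mc Z$ is flat over $S$ and that its formation commutes with passage to fibres. By (C1) and (C2),
\begin{equation}\label{same}
\mc Z_*=\mc C_*.
\end{equation}

\subsection{The normal bundle}
Fix $s\in S(k)$, and denote by $C$, $R_i$, $D_i$ and $Z$ the fibres over $s$. The completed local ring of $Z$ at each $x_i$ is
\[k[[z]]\times_{k[z]/(z^m)}k[[y,z]]/(z^m)=k[[y,z]]/(yz^m).\]
Thus $Z$ is lci. Let $\mc N$ be its normal bundle in $X'$.

At $x_0$ we may take $z=z_0$, and take for $y$ an equation of the image in $B$ of the branch of $C$. We then complete $y,z$ to formal coordinates $y,z,u_1,\dots,u_e$ on $X'$ such that
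\begin{equation}\label{coord}
I_Z=(yz^m,u_1,\dots,u_e),\quad I_C=(y,u_1,\dots,u_e),\quad I_{R_0}=(z^m,u_1,\dots,u_e).
\end{equation}
Put $Z'=C\cup R_1\cup\dots\cup R_e$ and $\mc N_0=\ker(\mc N\to\mc N|_{Z'})$.

\begin{lemma}\label{normal}\leavevmode
\begin{enumerate}[label=\emph{(\alph*)}]
\item For $i\geq1$ we have $H^1(R_i,\mc N|_{R_i}(-D_i))=0$.
\item We have $H^1(Z',\mc N|_{Z'})=0$.
\item On $R_0\simeq mH$ there is an exact sequence
\[0\to T_{X'/B}|_{R_0}(-D_0)\to\mc N_0\xrightarrow{\ \kappa\ }\OO_B(mH)|_{mH}\to0,\]
where, away from $x_0$, $\kappa$ is the natural map between normal bundles. The term on the left has vanishing $H^1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The sheaf is a successive extension of copies of $\rho_i^*\mc N(-1)$. Consider the regular immersions $R_i\subset X'\times_BD_i\subset X'$. They show that $\rho_i^*N_{R_i/X'}$ is an extension of $\OO_{\P^1}^2$ by the normal bundle of $\rho_i$ in $X'_{b_i}$, which is ample. Hence $H^1(\P^1,\rho_i^*N_{R_i/X'}(-1))=0$. The natural map $\rho_i^*N_{R_i/X'}\to\rho_i^*\mc N$ is an isomorphism away from $0$, and the assertion follows.

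(b) By (a), it suffices to prove that $H^1(C,\mc N|_C)=0$. By duality, we must show that every $\omega\in H^0(C,\mc N^\vee|_C\otimes\omega_C)$ is zero. The map $\mc N^\vee|_C\to\Omega^1_{X'}|_C$ is injective, since it is so at the generic point of the integral curve $C$. We may thus view $\omega$ as a section of $\Omega^1_{X'}|_C\otimes\omega_C$.

Let $i\geq1$. Along $D_i$, the field $v_i$ is the derivative of $\P^1\times D_i\to X'$ in the direction of $\P^1$. Hence $v_i(a)$ vanishes on $D_i$ for every local section $a$ of $I_Z$. So $\langle\omega,v_i\rangle\in H^0(C,\omega_C\otimes A)$ vanishes to order $m$ at $x_i$, and it is zero by \eqref{m}.

By \eqref{coord}, near $x_0$ we can write $\omega=(az^m\,dy+\sum a_j\,du_j)\otimes dz$. The $v_i$ span $T_{X'/B}$ there, so all the $a_j$ are zero. Thus $\omega$ vanishes to order $m$ at $x_0$. By \eqref{m} again, $\langle\omega,v\rangle=0$ for every $v\in H^0(X',T_{X'}\otimes A)$. Therefore $\omega=0$.

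(c) Away from $x_0$, this is the normal bundle sequence of a section of a smooth morphism. At $x_0$ we use \eqref{coord}. We have $\mc N_0=\mc Hom(I_Z,I_{Z'}/I_Z)$, and $I_{Z'}/I_Z$ is the free $\OO_{R_0}$-module generated by $y$. A section $n$ of $\mc N_0$ is therefore given by $n(yz^m)=ya$ and $n(u_j)=ya_j$, with $a,a_j\in\OO_{R_0}$ arbitrary. Away from $x_0$ we have $\kappa(n)=n(z^m)=a$. So $\kappa$ extends across $x_0$, is surjective, and has the stated kernel. The last assertion follows from \eqref{free}.
\end{proof}

\subsection{Fixing a linear system on the base}
We recall a special case of Mumford's construction $\on{Div}$ \cite[Chapter 5, \S3]{GIT}. Let $\mc U\subset\on{Hilb}(X')$ be the locus of one-dimensional subschemes $Z_1$ such that $R^1f'_*\OO_{Z_1}=0$ and $f'_*\OO_{Z_1}$ is pure of dimension $1$. The first condition is open. Where it holds, the direct image is flat over the parameter space and commutes with base change. The second condition is then open as well \cite[2.3.1]{HL}.

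Over $\mc U$, the direct image is locally the cokernel of a square matrix which is injective on fibres. Its zeroth Fitting ideal therefore defines a relative effective Cartier divisor, whence a morphism $\on{Div}\colon\mc U\to\on{Hilb}(B)$. The construction is local on $B$. In particular, it also applies to infinitesimal deformations of $Z_1\cap f'^{-1}(V)$ in $f'^{-1}(V)$, for $V\subset B$ open.

Let $g=f'|_Z$. It is finite on $C\cup R_0$, and for $i\geq1$ the sheaf $\OO_{R_i}(-D_i)$ has no cohomology. Hence $Rg_*\OO_Z=g_*\OO_{C\cup R_0}$. It follows that $[Z]\in\mc U$ and $\on{Div}(Z)=f_*[C]+mH$. By assumption, the line bundle $L$ of this divisor is independent of $s$. Let $\mc U_L\subset\mc U$ be the scheme-theoretic inverse image of the linear system $|L|$.

\begin{lemma}\label{unobs}
The scheme $\mc U_L$ is smooth at $[Z]$.
\end{lemma}

\begin{proof}
Let $F_C$ and $h$ be equations of $f_*[C]$ and $H$, so that $F=F_Ch^m\in H^0(B,L)$. Applying $\on{Div}$ to first order deformations gives a $k$-linear map of Zariski sheaves $\nu\colon g_*\mc N\to L/F\OO_B$. Define
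\[\mc P=\{(n,G)\in g_*\mc N\oplus L:\ \nu(n)=G\bmod F\}.\]

We first show that the obstructions lie in $H^1(B,\mc P)$. Let $\Lambda'\to\Lambda$ be a surjection of Artin local $k$-algebras with residue field $k$, whose kernel is one-dimensional. A $\Lambda$-point of $\mc U_L$ at $[Z]$ is given by a deformation $Z_\Lambda$ of $Z$ and an equation $F_\Lambda\in H^0(B,L)\otimes\Lambda$ of $\on{Div}(Z_\Lambda)$ which reduces to $F$.

By Lemma \ref{normal}(a) and the finiteness of $g$ on $C\cup R_0$, we have $R^1g_*\mc N=0$. As $Z$ is lci, $Z_\Lambda$ therefore lifts to $\Lambda'$ over every affine open subset of $B$. On such a subset, $F_\Lambda$ lifts to an equation of the resulting divisor. The liftings of $Z_\Lambda$ form a torsor under $g_*\mc N$, and those of $\on{Div}(Z_\Lambda)$ form a torsor under $L/F\OO_B$. Being a morphism of deformation functors, $\on{Div}$ is equivariant with respect to $\nu$. So the liftings of the pair $(Z_\Lambda,F_\Lambda)$ form a torsor under $\mc P$. It suffices to prove that $H^1(B,\mc P)=0$.

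Let $\mc P_0\subset\mc P$ be the subsheaf defined by $n\in g_*\mc N_0$. Since $\mc P\to g_*\mc N$ is surjective and $R^1g_*\mc N_0=0$, we have $\mc P/\mc P_0=g_*(\mc N|_{Z'})$. This sheaf has vanishing $H^1$ by Lemma \ref{normal}(b).

For a local section $n$ of $g_*\mc N_0$, we claim that $\nu(n)=F_C\,\kappa(n)$. Outside $H$ both sides vanish. Outside $f(C)$, the scheme $Z$ and its deformations embed into $B$, and $\on{Div}$ is the image; this gives the formula there. The set $H\cap f(C)$ is finite, and $L/F\OO_B$ has no non-zero section with finite support. This proves the claim.

Consequently $\mc P_0$ consists of the pairs $(n,F_CG')$, where $G'$ is a section of $\OO_B(mH)$ restricting to $\kappa(n)$. By Lemma \ref{normal}(c), we get an exact sequence
\[0\to g_*\bigl(T_{X'/B}|_{R_0}(-D_0)\bigr)\to\mc P_0\to\OO_B(mH)\to0.\]
Both ends have vanishing $H^1$, by Lemma \ref{normal}(c) and \eqref{m}.
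\end{proof}

\begin{proof}[Proof of Theorem \ref{smooth}]
As $S$ is reduced, the morphism $S\to\mc U$ defined by $\mc Z$ factors through $\mc U_L$. By Lemma \ref{unobs}, it factors through a quasi-compact open subset $U$ of the smooth locus. We conclude by \eqref{same}.
\end{proof}

\section{Families of curves attached to a divisible cycle class}

In this section we prove the following theorem, in which rational connectedness plays no role.

\begin{thm}\label{family}
Let $Y$ be a smooth projective connected fourfold over $k$. Let $w\in H_4(Y)$ and $\Gamma\in CH^2(Y)$ satisfy $\on{cl}(\Gamma)=Nw$, where $N>1$ is a power of $\ell$. Let $x_0,\dots,x_e\in Y(k)$ be distinct points with non-zero tangent vectors $\xi_i$. Then there are a reduced affine scheme $S$ and a family of curves $\mc C\subset Y\times S$ with the following properties.
\begin{enumerate}[label=\emph{(\alph*)}]
\item The closed fibres of $\mc C$ are integral, lci and rationally equivalent to each other. Each $x_i$ is a smooth point of each fibre, with tangent direction $\xi_i$.
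\item As a Galois module, $H_2(S)\otimes\Q_\ell\simeq\Q_\ell\oplus\Q_\ell(-1)$.
\item There is $u\in H_2(S)$ such that $\mc C_*u-4w$ is torsion.
\end{enumerate}
\end{thm}

We fix a primitive $N$-th root of unity $\zeta\in k^*=K_1(k)$ and a very ample line bundle $\OO_Y(1)$.

\subsection{A relation in $K_1$}

\begin{lemma}\label{k1}
There is $\gamma\in K_0(Y)$ such that $\gamma\cdot\zeta=0$ in $K_1(Y)$, and such that $\on{ch}_0(\gamma)=\on{ch}_1(\gamma)=0$ and $\on{ch}_2(\gamma)=2\Gamma$ in $CH^*(Y)\otimes\Q$.
\end{lemma}

\begin{proof}
Let $\tau\in H^0_M(k,\Z/N(1))$ be the motivic class whose Bockstein is $\zeta$. By the Beilinson--Lichtenbaum form of the norm residue theorem \cite[Theorem 6.17]{Voe}, the map
\[H^4_M(Y,\Z/N(3))\longrightarrow H^4(Y,\mu_N^{\otimes3})\]
is injective. As $\on{cl}(\Gamma)$ is divisible by $N$, we get $\tau\cdot\Gamma=0$. Applying the Bockstein, we find that $\zeta\cdot\Gamma=0$ in $H^5_M(Y,\Z(3))=CH^3(Y,1)$. This group is the homology of the Gersten complex
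\[\bigoplus_{y\in Y^{(1)}}K_2(k(y))\to\bigoplus_{y\in Y^{(2)}}k(y)^*\to\bigoplus_{y\in Y^{(3)}}\Z.\]
Write $\Gamma=\sum n_j[\Gamma_j]$ and put $\gamma_0=\sum n_j[\OO_{\Gamma_j}]$. Let $F^\bullet$ be the filtration of $K_1(Y)$ by codimension of support. Quillen's coniveau spectral sequence \cite[\S7.5]{Qui} now gives $\gamma_0\cdot\zeta\in F^3$.

The duality $D=R\mc Hom(-,\OO_Y)$ acts on $K$-theory with supports, compatibly with localization. On $K_1$ it sends an automorphism to the inverse of its transpose. At a point $y$ of codimension $3$ we have $D(k(y))\simeq k(y)[-3]$. The shift and the inverse each contribute a sign, so $D$ acts trivially on the corresponding group $k(y)^*$. Hence $D$ acts trivially on $F^3/F^4$. Since $D(\gamma_0\cdot\zeta)=-D(\gamma_0)\cdot\zeta$, it follows that $(\gamma_0+D\gamma_0)\cdot\zeta\in F^4$.

The group $F^4$ is generated by the elements $[\OO_y]\cdot a$, with $y\in Y(k)$ and $a\in k^*$. The group of zero-cycle classes of degree $0$ is divisible and $k^*$ is torsion, so these elements do not depend on $y$. Thus the push-forward $F^4\to K_1(k)$ is injective. We may therefore take
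\[\gamma=\gamma_0+D\gamma_0-\chi(\gamma_0+D\gamma_0)\,[\OO_{x_0}].\qedhere\]
\end{proof}

\subsection{A singular surface}
Let $Q$ be the complement of the diagonal in $\P^1\times\P^1$. It is affine, and it is an affine line bundle over $\P^1$. Its Picard group is freely generated by $\mc L=\on{pr}_1^*\OO(1)$. Let $\Sigma_0\subset Q$ be the union of the four affine lines
\[\{x=0\},\qquad\{x=\infty\},\qquad\{y=1\},\qquad\{y=\zeta\}.\]
They form a quadrilateral, so $\OO(\Sigma_0)^*=k^*$ and $\on{Pic}(\Sigma_0)=k^*$. Write $x=X_1/X_0$. On the four lines, $\mc L$ is trivialized by $X_0$, $X_1$, $X_1-X_0$ and $X_1-\zeta X_0$, respectively. Comparing these trivializations at the vertices shows that $\mc L|_{\Sigma_0}$ has class $\zeta^{\pm1}$.

Identify $\Sigma_0$ with the curve $st(1-s)(1-t)=0$ in $\A^2$, and glue:
\[\Sigma:=Q\cup_{\Sigma_0}\A^2.\]
This is a reduced affine surface. The Mayer--Vietoris sequence for units and Picard groups shows that $\on{Pic}(\Sigma)$ is freely generated by a line bundle $\mc M$ with $\mc M|_Q\simeq\mc L^{\otimes N}$. Let $\theta=c_1(\mc M)$. By the Kummer sequence, $\on{Pic}(\Sigma)\otimes\Z_\ell$ embeds into $H^2(\Sigma,\Z_\ell(1))$ with torsion-free cokernel. Hence
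\begin{equation}\label{prim}
\langle\theta,u_0\rangle=1\quad\text{for some }u_0\in H_2(\Sigma).
\end{equation}
We have $H^1(\Sigma_0,\Q_\ell)=\Q_\ell$, with trivial Galois action. The Mayer--Vietoris sequence in cohomology therefore gives
\begin{equation}\label{h2}
H^2(\Sigma,\Q_\ell(1))=\Q_\ell\,\theta\oplus\Q_\ell(1).
\end{equation}

\begin{lemma}\label{bundle}
There is a vector bundle $E$ of rank $r\geq3$ on $Y\times\Sigma$, trivial on each $\{x_i\}\times\Sigma$, such that for some integers $a$ and $c\geq0$ we have
\[[E|_{Y\times Q}]=r[\OO_Y(a)]+p^c\,\gamma\boxtimes([\mc L]-1)\quad\text{in }K_0(Y\times Q).\]
\end{lemma}

\begin{proof}
We use Weibel's homotopy $K$-theory $KH$. It agrees with $K$-theory on regular schemes, it has Mayer--Vietoris sequences for closed covers, and $K[1/p]\simeq KH[1/p]$ in characteristic $p$; see \cite{Wei} and \cite[\S9]{TT}.

Cover $\Sigma_0$ by one of its lines and the union of the three others. We find that $KH_n(\Sigma_0)=K_n(k)\oplus\partial K_{n+1}(k)$, where $\partial$ is the boundary map, and that $[\mc L|_{\Sigma_0}]-1=\pm\partial(\zeta)$. By Lemma \ref{k1},
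\[\gamma\boxtimes([\mc L|_{\Sigma_0}]-1)=\pm\partial(\gamma\cdot\zeta)=0\quad\text{in }KH_0(Y\times\Sigma_0).\]
Hence some element of $KH_0(Y\times\Sigma)$ restricts to $\gamma\boxtimes([\mc L]-1)$ on $Y\times Q$ and to $0$ on $Y\times\A^2$. Since $K_2(k)=0$, the map $KH_0(\Sigma)\to K_0(Q)\oplus K_0(\A^2)$ is injective. As $\gamma$ has rank $0$, our element therefore vanishes on each $\{x_i\}\times\Sigma$.

After multiplying by a power $p^c$, we obtain $z\in K_0(Y\times\Sigma)$ which restricts to $p^c\gamma\boxtimes([\mc L]-1)$ on $Y\times Q$ and to $0$ on each $\{x_i\}\times\Sigma$. Write $z=[E_1]-[E_2]$, with $E_1$ and $E_2$ vector bundles. As $\Sigma$ is affine, $E_2$ is a subbundle of some $\OO_Y(a)^n$; let $E_3$ be the quotient. Then $E_1\oplus E_3$ has class $z+n[\OO_Y(a)]$, and it is stably free on each $\{x_i\}\times\Sigma$. Adding enough copies of $\OO_Y(a)$ gives $E$.
\end{proof}

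\subsection{Degeneracy loci}
The counting argument in the next proof is due to Poonen and Slavov \cite{PoS}.

\begin{lemma}\label{bertini}
For $b\gg0$ there are a morphism $S_1\to\Sigma$ as in Lemma \ref{acyclic}, with $S_1$ quasi-affine, and a map $\OO^{r-2}\to E(b)$ on $Y\times S_1$ whose degeneracy scheme is a family of curves satisfying Theorem \ref{family}\emph{(a)}.
\end{lemma}

\begin{proof}
Let $\Xi\subset Y$ be the union of the first infinitesimal neighbourhoods of the $x_i$. The bundle $E(b)$ is trivial on the affine scheme $\Xi\times\Sigma$. On the component at $x_i$, prescribe the map $\OO^{r-2}\to E(b)$ with matrix
\[\begin{pmatrix}1_{r-3}&0\\0&{}^t(u_1,u_2,u_3)\end{pmatrix},\]
where $u_1,u_2,u_3$ form a basis of the cotangent vectors annihilating $\xi_i$. For $b\gg0$, the extensions of this map to the fibres $Y\times\{t\}$ are parametrized by a torsor $\mathbb V\to\Sigma$ under a vector bundle. We may also assume that $I_\Xi E(b-3)$ is globally generated. Then, for each $t\in\Sigma(k)$, the elements of the affine space $\mathbb V_t$ take arbitrary values at any four distinct points outside $\Xi$.

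For $v\in\mathbb V_t$, let $C_v$ be the degeneracy scheme. All its components have dimension at least $1$. Near $x_i$ it is a smooth curve with tangent direction $\xi_i$. Matrices of size $r\times(r-2)$ and of rank at most $r-4$ have codimension $8$. Hence, for $v$ outside a closed subset of codimension at least $4$, the rank is everywhere at least $r-3$, and $C_v$ is locally defined by three equations.

We claim that the constructible set of those $v$ for which $C_v$ is reducible has codimension at least $2$. Let $\F_q$ be a large field of definition, and choose $v\in\mathbb V_t(\F_q)$ uniformly at random. For $y\in Y(\F_q)\setminus\Xi$, the events $y\in C_v$ have probability $q^{-3}+O(q^{-4})$, and any four of them are independent. The number $M(v)$ of these events that occur has mean $\mu=q+O(q^{1/2})$ and fourth central moment at most $\mu+3\mu^2$. Therefore
\begin{equation}\label{prob}
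\on{Prob}\bigl(M(v)\geq3q/2\bigr)=O(q^{-2}).
\end{equation}
Suppose that $C_v$ is reducible for all $v$ in an irreducible locally closed subset of codimension at most $1$. After a dominant quasi-finite base change, two distinct geometric components of $C_v$ are defined in the family. Apply the Lang--Weil estimates to the base and to these two components. We find that $M(v)\geq2q-O(q^{1/2})$ with probability at least a positive constant times $q^{-1}$. This contradicts \eqref{prob} and proves the claim.

Thus, outside codimension $2$ in $\mathbb V_t$, the scheme $C_v$ is an irreducible lci curve. It is smooth at $x_0$, hence integral. Consider the open subset of $\mathbb V$ over which the rank is everywhere at least $r-3$ and $\dim C_v=1$. Over it the degeneracy scheme is flat. Let $S_1$ be the open subset over which its fibres are also geometrically integral \cite[12.2.4]{EGA}.

By the Porteous formula \cite[Theorem 14.4]{Ful}, $[C_v]=c_3(E_t(b))$ in $CH_1(Y)$. This class is independent of $t$, because any two points of $\Sigma$ are joined by a chain of affine lines.
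\end{proof}

\begin{proof}[Proof of Theorem \ref{family}]
Let $S\to S_1$ be a torsor under a vector bundle with $S$ affine \cite[Lemme 1.5]{Jou}, and let $\mc C$ be the induced family. The scheme $S$ is smooth over $\Sigma$, hence reduced, and (a) holds. By Lemma \ref{acyclic}, we may identify the groups $H^2$ and $H_2$ of $S$ with those of $\Sigma$. Then (b) follows from \eqref{h2}.

The Galois module $H^4(Y,\Q_\ell(2))$ is pure of weight $0$ \cite{WeilI}. By \eqref{h2}, $\mc C^*$ therefore maps it into $\Q_\ell\,\theta$. We can thus compute $\mc C^*$ after restriction to the smooth variety $S_Q=S\times_\Sigma Q$, where $\theta$ becomes $N\eta$ with $\eta=c_1(\mc L)\neq0$.

On $Y\times S_Q$ the Porteous formula gives $[\mc C]=c_3(E(b))$. The class $\gamma(b)\boxtimes([\mc L]-1)$ has $\on{ch}_j=0$ for $j\leq2$ and $\on{ch}_3=2\Gamma\times\eta$. So, with rational coefficients, its Chern classes satisfy $c_1=c_2=0$ and $c_3=4\Gamma\times\eta$. By Lemma \ref{bundle}, $[\mc C]$ is the sum of $4p^c\,\Gamma\times\eta$ and of a class pulled back from $Y$. Since $\on{cl}(\Gamma)=Nw$, we obtain
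\[\mc C^*\alpha=4p^c\langle\alpha,w\rangle\,\theta\qquad\text{for all }\alpha\in H^4(Y,\Q_\ell(2)).\]
With $u_0$ as in \eqref{prim}, the class $u=p^{-c}u_0$ satisfies (c).
\end{proof}

\section{Proof of Theorem \ref{main}}

\begin{proof}[Proof of Theorem \ref{main}]
As $X$ is a retract of $X\times\P^n$, we are free to replace $X$ by such a product. If $B$ is a point, we use $X\times\P^2\to\P^2$. If $B$ is a curve, we use $X\times\P^1\to B\times\P^1$. The latter is admissible because $f$ has a section \cite{dJS}, which lies in the smooth locus of $f$ since $X$ is smooth. After multiplying by a further projective space, we may assume that $B$ is a surface and that $\dim X\geq5$. Let $H$ be as in Definition \ref{adm}, and let $w\in H_4(X)^{(1)}$.

\emph{Step 1: passage to a fourfold.} The locally closed subscheme $\Theta=f^{-1}(H\cap B^\circ)$ is smooth of codimension $1$ in $X$. Let $W\subset X$ be a general complete intersection of very ample divisors, of dimension $5$. It meets $\Theta$ transversally in a non-empty set. By the weak Lefschetz theorem, $H_4(W)\to H_4(X)$ is an isomorphism, so we may regard $w$ as a Tate class on $W$.

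Choose $a\geq2$ annihilating the torsion of $H^4(W,\Z_\ell)$, and a general pencil of hypersurface sections of $W$ of degree $a$. It is a Lefschetz pencil, and its general member meets $\Theta$ transversally in a non-empty set. By Lemma \ref{lift}, there are such a member $Y$ and a class $w'\in H_4(Y)^{(1)}$ with $i_*w'=w$, where $i\colon Y\to X$ is the inclusion.

The restriction $H^4(W,\Z_\ell(2))\to H^4(Y,\Z_\ell(2))$ is injective with torsion-free cokernel \cite[4.1.6]{WeilII}. So a torsion class on $Y$ is the restriction of a torsion class $\beta$ on $W$. Its image in $H_4(W)$ is $\beta\cup[Y]$, which vanishes by the choice of $a$. Hence
\begin{equation}\label{tors}
i_*\bigl(H_4(Y)_{\on{tors}}\bigr)=0.
\end{equation}

By $(T_\ell)$, there are a power $N>1$ of $\ell$ and $\Gamma\in CH^2(Y)\otimes\Z_\ell$ such that $Nw'=\on{cl}(\Gamma)$. The element $\Gamma$ is congruent modulo $N$ to an element of $CH^2(Y)$. After changing $w'$ and $w$ by algebraic classes, we may thus assume that $\Gamma\in CH^2(Y)$.

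\emph{Step 2: a family of curves.} Choose $x_0\in Y\cap\Theta$, and $\xi_0\in T_{x_0}Y$ transversal to $\Theta$. The differential of $f|_Y$ is generically non-zero, and $f(Y)\not\subset H$. General points and tangent vectors of $Y$ therefore complete $(x_0,\xi_0)$ to a marking of $X$. Let $S$, $\mc C$ and $u$ be given by Theorem \ref{family}. We view $\mc C$ as a family of curves in $X$. By \eqref{tors}, $\mc C_*u=4w$ in $H_4(X)$.

\emph{Step 3: smoothing.} The family $\mc C$ satisfies the hypotheses of Theorem \ref{smooth}. We obtain a morphism $\varphi\colon S\to U$ with $U$ smooth, such that $\mc Z_{U*}\varphi_*u$ is the image of $4w$ in $H_4(X\times\P^1)$.

Since $U$ is smooth, $H^2(U,\Q_\ell(1))$ has weights $\geq0$ \cite[3.3.5]{WeilII}, and so $H_2(U)\otimes\Q_\ell$ has weights $\leq0$. Hence $\varphi_*$ kills the summand $\Q_\ell(-1)$ of $H_2(S)\otimes\Q_\ell$, which has weight $2$. By Theorem \ref{family}(b), $\varphi_*u$ is then a Tate class. Lemma \ref{open} shows that $\mc Z_{U*}\varphi_*u$ is algebraic. Projecting to $X$, we conclude that $4w$ is algebraic.
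\end{proof}

\section{Proof of Corollaries \ref{index} and \ref{h3}}

\begin{proof}[Proof of Corollary \ref{index}]
(a) Restriction to the generic fibre maps $CH_2(X)$ onto $CH_0(V)$. Hence the image of $f_*\colon CH_2(X)\to CH_2(B)=\Z$ is generated by the index of $V$. Now apply Theorem \ref{main}.

(b) We have $\dim X\geq5$, so $H_4(X)\simeq H_4(B\times\P^n)$ by the weak Lefschetz theorem. The class of $B\times\{\on{pt}\}$ thus comes from a Tate class on $X$ of degree $1$ over $B$. The index of $V$ divides $a$, and by (a) it is prime to $a$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{h3}]
The quotient $H_4(X)/H_4(X)^{(1)}$ is torsion-free. By Theorem \ref{main}, it is the cokernel of $CH^2(X)\otimes\Z_\ell\to H^4(X,\Z_\ell(2))$. By \cite[Th\'eor\`eme 2.2]{CTK}, the torsion of this cokernel is the quotient of $H^3_{\on{nr}}(k(X),\Q_\ell/\Z_\ell(2))$ by its maximal divisible subgroup. The unramified group is therefore divisible.

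The fibres over $B^\circ$ are rationally connected. So, over any algebraically closed extension of $k$, the group $CH_0(X)$ is supported on a fixed surface dominating $B$. By \cite[Proposition 3.2]{CTK}, the unramified group then has finite exponent. Hence it is zero.
\end{proof}

\begin{rmk}\label{sharp}
Corollary \ref{index}(b) depends on the ground field, as a classical specialization argument shows. Let $4\leq n\leq8$, and choose a subset $I\subset\{0,1,2\}^2$ with $n+1$ elements. Consider the cubic form
\[\sum_{(i,j)\in I}x^iy^jX_{ij}^3.\]
It has no non-trivial zero over an extension of $\C((x))((y))$ of degree prime to $3$, because its non-zero terms have distinct valuations. The cubic that it defines over $\C(x,y)$ therefore has index $3$. A very general divisor $X\subset\P^2_\C\times\P^n_\C$ of bidegree $(4,3)$ specializes to the homogenization of this form. Hence every $2$-cycle on $X$ has degree divisible by $3$ over $\P^2$, although $X$ is smooth and carries an integral Hodge class of degree $1$. The same form, taken over $k$, shows that the smoothness of the total space is needed in Corollary \ref{index}(b).
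\end{rmk}

\begin{rmk}\label{nec}
Let $Z\subset\P^n$ be smooth of codimension at least $2$, and let $X$ be the blow-up of $\P^n$ along $Z$. The cycle map for $1$-cycles on $Z$ is a direct summand of the cycle map for $2$-cycles on $X$. For odd $\ell$, the conclusion of Theorem \ref{main} for rational varieties therefore contains the conclusion of Theorem \ref{schoen}. In particular, it implies the Tate conjecture for divisors on surfaces.
\end{rmk}

\end{document}
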